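\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{fullpage}
\usepackage[colorlinks=true,citecolor=red,linkcolor=blue]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Ent}{\mathbf{H}}
\newcommand{\ball}{\mathcal{B}}
\newcommand{\Cobs}{C_{\mathrm{obs}}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\theoremstyle{plain}
\newtheorem{pr}{Proposition}[section]
\newtheorem{tm}[pr]{Theorem}
\newtheorem{lm}[pr]{Lemma}
\newtheorem{cor}[pr]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[pr]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Optimal exponents for the vanishing of eigenfunctions and the observability of the Schr\"odinger equation in the torus}
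\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine, up to an arbitrarily small loss in the exponent, how small a Laplace eigenfunction or a free Schr\"odinger wave on $\T^d$ can be on a small ball. Every eigenfunction with eigenvalue $\lambda^2$ vanishes to order $O(\lambda^{\frac{d-2}{d-1}+\eps})$, and for $d\geq3$ every quantum limit gives mass at least $\exp(-Cr^{3-d-\eps})$ to each ball of radius $r$. These are the exponents conjectured by Germain, Moyano and Zhu. The logarithm of the observability constant from such a ball is $r^{2-d}/T$, up to a factor $C(rT)^{-\eps}$, for all times $T\leq2\pi$. The main ingredient is a general theorem on integer points of height at most $B$: up to a factor $B^\eps$, the only obstruction to interpolating them by polynomials of low degree is their concentration on a variety of bounded degree.
\end{abstract}

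\section{Introduction}

A free Schr\"odinger wave on the torus $\T^d=\R^d/(2\pi\Z)^d$ can be recovered in a stable way from its values on any nonempty open set. The stability deteriorates when the set shrinks, and our aim is to find at which rate.

\medskip

Let $d\geq2$ and consider
\begin{equation}\label{eq:schro}
i\partial_tu-\Delta u=0\quad\text{in }\R\times\T^d,\qquad u(0,\cdot)=u_0\in L^2(\T^d).
\end{equation}
We write $\Cobs(T,\omega)$ for the smallest constant such that, for all $u_0$,
\[
\|u_0\|_{L^2(\T^d)}^2\leq\Cobs(T,\omega)\int_0^T\|e^{-it\Delta}u_0\|_{L^2(\omega)}^2\,dt .
\]
Our first result identifies the growth of this constant for a ball $\ball(x_0,r)$, with no relation imposed between $r$ and $T$.

\begin{tm}\label{thm:obs}
There are $c,r_0>0$ depending only on $d$ with the following property. For every $\eps>0$ there is $C=C(d,\eps)$ such that, for $0<r\leq r_0$ and $0<T\leq2\pi$,
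\begin{equation}\label{eq:main}
\exp\Big(c\,\frac{r^{2-d}}{T}\Big)\leq\Cobs\big(T,\ball(x_0,r)\big)\leq\exp\Big(\frac{C}{(rT)^{\eps}}\,\frac{r^{2-d}}{T}\Big).
\end{equation}
\end{tm}

By orthogonality in time, the case $T=2\pi$ is a statement about eigenfunctions, for which we prove more. Set $\mathcal N_d(\lambda)=\#\{\xi\in\Z^d:|\xi|=\lambda\}$. The order of vanishing of $u$ at $x_0$ is the least $|\alpha|$ with $\partial^\alpha u(x_0)\neq0$. A quantum limit is a weak limit of measures $|u_j|^2dx$, where the $u_j$ are normalized eigenfunctions whose eigenvalues tend to infinity.

\begin{tm}\label{thm:eig}
For every $\eps>0$ there is $C=C(d,\eps)$ such that the following holds for all $u\neq0$ with $-\Delta u=\lambda^2u$, $\lambda\geq1$, all $x_0\in\T^d$ and all $0<r<1$.
\begin{enumerate}[label=(\roman*)]
\item The order of vanishing of $u$ at $x_0$ is at most $C\lambda^{\frac{d-2}{d-1}+\eps}$, and also at most $C\,\mathcal N_d(\lambda)^{\frac1{d-1}+\eps}$.
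\item $\|u\|_{L^2(\T^d)}\leq\exp(Cr^{2-d-\eps})\|u\|_{L^2(\ball(x_0,r))}$.
\item If $d\geq3$ and $\lambda\geq Cr^{-d^2}$, then (ii) holds with $r^{3-d-\eps}$ in place of $r^{2-d-\eps}$. Moreover, for $d\geq3$, every quantum limit $\nu$ satisfies $\nu(\ball(x_0,r))\geq\exp(-Cr^{3-d-\eps})$.
\end{enumerate}
\end{tm}

All these exponents are optimal. This follows from \eqref{eq:main} with $T=2\pi$ for (ii), and from the examples of \cite{GMZ24} for (i) and (iii).

Both theorems come from a result on arbitrary sets of integer points. For a finite set $Z\subset\Z^n$, the \emph{interpolation degree} $\rho(Z)$ is the least $m\geq0$ such that every function on $Z$ is the restriction of a polynomial of degree at most $m$. By duality, it is the largest order of vanishing of a nonzero trigonometric polynomial with spectrum in $Z$. A \emph{variety} always means an irreducible algebraic subset of $\C^n$. We put
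\[
\mu_D(Z)=\max\big\{\#(Z\cap V)^{1/\dim V}:\ V\text{ a variety},\ \dim V\geq1,\ \deg V\leq D\big\}
\]
and $[B]^n=\Z^n\cap[-B,B]^n$.

\begin{tm}\label{thm:interp}
For all $n\geq1$ and $\eps>0$ there are constants $C$ and $D$ such that, for every $B\geq2$ and every $Z\subset[B]^n$,
\[
\rho(Z)\leq C\,B^\eps\,\mu_D(Z).
\]
\end{tm}

\begin{rmk}
On a variety of dimension $k$ and degree at most $D$, the polynomials of degree at most $m$ span a space of dimension at most $D(m+1)^k$ \cite{Cha89}. Hence $\mu_D(Z)\leq D(\rho(Z)+1)$, and Theorem~\ref{thm:interp} determines $\rho(Z)$ up to a factor $O(B^\eps)$. Some dependence on $B$ is needed: for $\ell>D$, the set $Z=\{(x,x^\ell):1\leq x\leq\ell^4\}$ has $\mu_D(Z)=\ell^2$ and $\rho(Z)\geq\ell^3-1$.
\end{rmk}

\paragraph*{Bibliographical comments.}
The finiteness of $\Cobs(T,\omega)$ for open $\omega$ is due to Jaffard \cite{Jaf90} for $d=2$ and to Komornik \cite{Kom92} in general, both building on Kahane's theory \cite{Kah62}. The corresponding inequality for eigenfunctions is due to Connes \cite{Con76}. Potentials and rough observation sets are treated in \cite{AM14,BBZ13,Bou14,BZ25}, among other works.

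Much less is known about the size of the constant. The cost of fast observation was studied by Miller \cite{Mil04} and by Tenenbaum and Tucsnak \cite{TT09}. Z.~Tao \cite{Tao21} treated small balls for $d=2$ and $T=2\pi$. Le Balc'h and Yu \cite{LBY26}, whose work is our starting point, bounded $\Cobs(T,\ball(x_0,r))$ in every dimension by a tower of $d$ exponentials of a power of $(rT)^{-1}$.

On any closed manifold, eigenfunctions vanish to order $O(\lambda)$, by Donnelly and Fefferman \cite{DF88}. On $\T^2$ the order is $\lambda^{o(1)}$, see Bourgain and Rudnick \cite{BR11}. Along subsequences of density one, improvements follow from equidistribution at small scales \cite{Hez18,LR17}. Refining a construction of T\"aufer \cite{Tau17}, Germain, Moyano and Zhu \cite{GMZ24} produced eigenfunctions vanishing to order $c\,\mathcal N_d(\lambda)^{1/(d-1)}$ and, for $d\geq4$, quantum limits with $\nu(\ball(x_0,r))\leq C\exp(-cr^{3-d})$. They conjectured that both examples are extremal \cite[Conjectures 1 and 2]{GMZ24}.

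\paragraph*{Comparison of the main results with the existing literature.}
Theorem~\ref{thm:obs} replaces the tower of \cite{LBY26} by a single exponential with the correct exponents. For $d=2$ and $T=2\pi$, the estimate of \cite{Tao21} is a more precise form of our upper bound.

For $d\geq3$, the upper bound of \cite{GMZ24} on the order of vanishing is $2(d-2)\lambda+\lambda^{o(1)}$. To our knowledge, no bound $O(\lambda^{1-\delta})$ valid for all eigenfunctions has appeared in these dimensions. For quantum limits, \cite{GMZ24} settles the cases $d=2,3$. For $d\geq4$ it gives the lower bound $\exp(-Cr^{-h(d)-\eps})$, where $h(4)=6$ and $h(d)$ grows factorially. Theorem~\ref{thm:eig} replaces $h(d)$ by $d-3$.

We thus prove both conjectures of \cite{GMZ24} in all dimensions up to an $\eps$ in the exponent. They are stated there without $\eps$, and we do not reach that form. Nor do we remove the factor $(rT)^{-\eps}$ from \eqref{eq:main}.

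In the plane, Theorem~\ref{thm:interp} is close to the bounds of Binyamini, Cluckers and Novikov \cite{BCN24} for points on curves, whose dependence on the degree is optimal. We know of no such statement in higher dimension.

\paragraph*{Applications of the main results.}
By the Hilbert Uniqueness Method \cite{Cor07}, $\Cobs(T,\omega)^{1/2}$ is the cost of null controls supported in $(0,T)\times\omega$. So \eqref{eq:main} also determines this cost. We further obtain a Tur\'an-type inequality for arbitrary spectra.

\begin{cor}\label{cor:turan}
For all $n\geq1$ and $\eps>0$ there are $C$ and $D$ such that, if $B\geq2$, $0<r<1$, and $f$ has its spectrum in $Z\subset[B]^n$, then
\[
\|f\|_{L^2(\T^n)}\leq\exp\big(C(B/r)^\eps\mu_D(Z)\big)\|f\|_{L^2(\ball(x_0,r))}.
\]
\end{cor}

The inequalities of Nazarov \cite{Naz93} and Fontes-Merz \cite{FM06} apply to all measurable sets. Their exponents, however, involve the number of frequencies or the sizes of the coordinate projections of $Z$, which can be much larger than $\mu_D(Z)$.

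\paragraph*{Strategy of the proof.}
We use neither cluster decompositions nor an induction on the dimension of the torus. The proof has three parts.

First, we show that interpolation at integer points is automatically stable, for the usual and for the $p$-adic absolute values (Lemma~\ref{lm:stable}). The bilinear form used there is familiar from Cayley--Bacharach theory \cite{EGH96}. The archimedean case turns a bound on $\rho$ into an observability estimate, with a test function in the style of \cite{Kah62}. The $p$-adic case allows us to split a set into residue classes modulo $p$, at the price of a factor of about $p$ in $\rho$.

Second, we reveal the residues of a random point of $Z$ modulo random primes, one after the other, and follow a variety on which its class concentrates. The dimension of this variety can drop only a few times. While it equals $k$, each prime $p$ reveals about $k\log p$ of information. This forces the variety to become a point once the product of the primes slightly exceeds $\mu_D(Z)$. The gain of information comes from Siegel's lemma, used as in Walsh's work on the inverse sieve \cite{Wal12,Wal14}. The choice of a stable step is in the spirit of T.~Tao's entropy decrement argument \cite{TTao16}.

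Third, we estimate $\mu_D$ on spheres and paraboloids. As $D$ is bounded, known results of the determinant method of Bombieri and Pila \cite{BP89} are sufficient.

\section{Preliminary tools}

The \emph{total degree} of an algebraic set is the sum of the degrees of its irreducible components. By B\'ezout's inequality, the total degree of an intersection is at most the product of the total degrees. If a variety $V$ is not defined over $\Q$, its rational points also lie on a distinct conjugate of $V$. They therefore lie in a set of smaller dimension and of total degree at most $(\deg V)^2$.

\subsection{Integer points on varieties}

We use four known results. In (D1) and (D2), $V\subset\C^n$ is a variety defined over $\Q$, of dimension $k\geq1$ and degree $\ell$. In (D1)--(D3), the implied constants depend only on $n,\ell,\eps$. All box sizes are at least $2$.
\begin{enumerate}[label=(D\arabic*)]
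\item (Pila \cite{Pil95}.) We have $\#(V\cap[B]^n)=O(B^{k-1+1/\ell+\eps})$.
\item (Vermeulen \cite[Theorem 1.2]{Ver24}.) If $k\geq2$, $\ell\geq4$, and $V$ is not the preimage of a curve under a $\Q$-linear map, then $\#(V\cap[B]^n)=O(B^{k-1+\eps})$. The last hypothesis holds when $V$ contains no complex line with a real direction vector.
\item (A case of Heath-Brown \cite[Theorem 15]{HB02}.) Let $f\in\Z[x,\tau]$ be absolutely irreducible of degree $\ell$, with $\deg_xf\geq2$. Then $f$ has $O((RW)^\eps W^{1/2})$ integer zeros with $|x|\leq R$ and $|\tau|\leq W$.
\item (Castryck, Cluckers, Dittmann and Nguyen \cite[Theorem 3.1.1]{CCDN20}, applied to the homogenization of $f$.) Let $f\in\Z[x_1,\dots,x_{k+1}]$ be irreducible of degree $\ell\geq1$. There is a polynomial $g$, not divisible by $f$, which vanishes at all zeros of $f$ in $[B]^{k+1}$ and satisfies $\deg g\leq C_k\,\ell^4B^{2\ell^{-1/k}}\log B$.
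\end{enumerate}

\begin{lm}\label{lm:cover}
For all $n\geq1$ and $\gamma>0$ there are $C$ and $D$ with the following property. For every variety $V\subset\C^n$ and every $B\geq2$, the set $V\cap[B]^n$ is covered by at most $C(\deg V)^{5^n}B^\gamma$ varieties of degree at most $D$ and dimension at most $\dim V$.
\end{lm}

\begin{proof}
Let $\gamma'=5^{-n}\gamma$. Suppose that $V$ has degree $\ell>D$ and dimension $k$, so that $1\leq k<n$. We may assume that $x_1,\dots,x_k$ are algebraically independent on $V$. For $j>k$, let $f_j(x_1,\dots,x_k,x_j)$ be an irreducible polynomial vanishing on $V$. Its degree is at most $\ell$. The set $\bigcap_j\{f_j=0\}$ has finite fibres over a dense open subset of $\C^k$, so $V$ is one of its components. By B\'ezout's inequality, some $f=f_j$ has degree at least $D^{1/n}$.

If $\{f=0\}$ is defined over $\Q$, take $g$ from (D4). Otherwise let $g$ be a conjugate of $f$ that is not proportional to $f$. In both cases $g$ vanishes on $V\cap[B]^n$ but not on $V$, and $\deg g\leq C\ell^4B^{\gamma'}$ if $D$ is large. So $V\cap[B]^n$ is covered by varieties of dimension $k-1$ and total degree at most $C\ell^5B^{\gamma'}$. We repeat the construction on those of degree larger than $D$. It stops after fewer than $n$ rounds.
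\end{proof}

The next bound is classical.

\begin{lm}\label{lm:circle}
Any circle in $\R^d$ contains $O_{d,\eps}(B^\eps)$ points of $[B]^d$.
\end{lm}

\begin{proof}
We may assume that it contains three such points $a,a+v,a+w$. Put $G=|v|^2|w|^2-(v\cdot w)^2\geq1$. Every integer point of the circle is of the form $a+(sv+tw)/G$, with $s,t\in\Z$ and $|sv+tw|^2=G(s|v|^2+t|w|^2)$. Completing squares maps these pairs injectively to integer solutions of $y^2+Gz^2=N$, for some integer $1\leq N\leq B^{C}$. The number of solutions is at most $6$ times the number of divisors of $N$.
\end{proof}

\subsection{The interpolation degree}

Clearly $\rho$ is monotone, invariant under translations and dilations, and $\rho(Z)\leq\#Z$. It can be computed over $\Q$ or over $\C$. We write $\rho^+=\max(1,\rho)$.

\begin{lm}\label{lm:union}
We have $\rho(Z_1\cup Z_2)\leq\rho(Z_1)+\rho(Z_2)+1$.
\end{lm}

\begin{proof}
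We may assume that the sets are disjoint. Let $z\in Z_1$. Choose an affine function $h$ that vanishes at $z$ and nowhere on $Z_2$. Let $g$, of degree at most $\rho(Z_2)$, agree with $1/h$ on $Z_2$. Let $f$, of degree at most $\rho(Z_1)$, agree with $1_{\{z\}}$ on $Z_1$. Then $f(1-hg)=1_{\{z\}}$ on $Z_1\cup Z_2$. The case $z\in Z_2$ is symmetric.
\end{proof}

The following lemma says that doubling the degree makes interpolation stable. A direct use of Cramer's rule would lose $\exp(Cm\,\#Z\log B)$, which is far too much.

\begin{lm}\label{lm:stable}
Let $B\geq2$, $Z\subset[B]^n$, and let $m\geq\rho^+(Z)$ be an integer. Let $(\mathbb K,|\cdot|)$ be either $\C$ with the usual absolute value or $\Q$ with a $p$-adic absolute value. Then, for every $c:Z\to\mathbb K$,
\[
\max_{z\in Z}|c_z|\leq\exp(C_0\,m\log^2B)\max_{|\alpha|\leq2m}\Big|\sum_{z\in Z}c_zz^\alpha\Big|,
\]
where $C_0$ depends only on $n$.
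\end{lm}

\begin{proof}
If $c\neq0$, the last maximum is nonzero, and we normalize it to $1$. Enumerate $Z=\{z_1,\dots,z_J\}$ so that $c_i=c_{z_i}$ satisfies $|c_1|\geq\dots\geq|c_J|$. Put $a_i=\max(1,|c_i|)$ for $i\leq J$, and $a_i=1$ for $i>J$.

\emph{Step 1: A determinant inequality.} Fix $N\leq J$. As $\rho(Z)\leq m$, there are monomials $x^{\alpha_1},\dots,x^{\alpha_N}$ of degree at most $m$ such that $\Phi=(z_i^{\alpha_l})_{i,l\leq N}$ is invertible. Its determinant is a nonzero integer of ordinary size at most $(JB^m)^N$. For either absolute value, it follows that $|\det\Phi|\geq(JB^m)^{-N}$.

For $i\leq J$, let $v_i$ be the column vector $(z_i^{\alpha_l})_{l\leq N}$. The entries of the matrix $G=\sum_{i\leq J}c_iv_iv_i^{\mathsf T}$ have absolute value at most $1$, and
\begin{equation}\label{eq:gram}
\sum_{i\leq N}c_iv_iv_i^{\mathsf T}=G-\sum_{i>N}c_iv_iv_i^{\mathsf T}.
\end{equation}
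The left side has determinant $c_1\cdots c_N(\det\Phi)^2$. Splitting $G$ into its $N$ columns, we write the right side as $U\operatorname{diag}(w)\,U'^{\mathsf T}$. Here $U,U'$ are $N\times J$ matrices with entries of absolute value at most $B^m$, and $w=(1,\dots,1,-c_{N+1},\dots,-c_J)$. Any product of $N$ entries of $w$ has absolute value at most $a_{N+1}\cdots a_{2N}$. By the Cauchy--Binet formula, the determinant of the right side of \eqref{eq:gram} has absolute value at most $J^N(JB^m)^{2N}a_{N+1}\cdots a_{2N}$. Therefore
\begin{equation}\label{eq:det}
|c_1\cdots c_N|\leq K^N\,a_{N+1}\cdots a_{2N},\qquad K=J^5B^{4m}.
\end{equation}

\emph{Step 2: Iteration.} We claim that $a_1\cdots a_N\leq K^Na_{N+1}\cdots a_{2N}$ for every $N\geq1$. Let $N_0$ be the number of $i$ with $|c_i|\geq1$. For $N\leq N_0$ the claim is \eqref{eq:det}. For $N>N_0$, we use \eqref{eq:det} with $N_0$ to get $a_1\cdots a_N=|c_1\cdots c_{N_0}|\leq K^{N_0}$.

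Let $s_N=\frac1N\sum_{i\leq N}\log a_i$. The claim gives $s_N\leq s_{2N}+\frac12\log K$ for all $N$, and $s_N\leq\log K$ for $N\geq J$. Hence
\[
\log a_1=s_1\leq\big(1+\tfrac12\lceil\log_2J\rceil\big)\log K.
\]
Since $J\leq(2B+1)^n$, the lemma follows.
\end{proof}

\begin{lm}\label{lm:classes}
There is $C_1=C_1(n)$ such that, for every $B\geq2$, every $Z\subset[B]^n$ and every prime $p$,
\[
\rho^+(Z)\leq C_1\,p\,(\log B)^2\max_{a\in\Z^n}\rho^+\big(Z\cap(a+p\Z^n)\big).
\]
\end{lm}

\begin{proof}
Let $m$ be the maximum on the right, and let $t$ be the least integer with $2^t>\exp(C_0m\log^2B)$. It suffices to show that $\rho(Z)\leq2m+npt$. If this fails, there are integers $c_z$, $z\in Z$, with greatest common divisor $1$, such that $\sum c_zf(z)=0$ whenever $\deg f\leq2m+npt$. Choose $a\in Z$ with $p\nmid c_a$, and put $Z_a=Z\cap(a+p\Z^n)$. Modulo $p$, the polynomial
\[
h(x)=\prod_{j=1}^n\big(1-(x_j-a_j)^{p-1}\big)
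\]
is equal to $1$ on $Z_a$ and to $0$ on $Z\setminus Z_a$. Taking $f=h^tx^\alpha$, we find that $p^t$ divides $\sum_{z\in Z_a}c_zh(z)^tz^\alpha$ for all $|\alpha|\leq2m$. But $c_ah(a)^t$ is prime to $p$. The $p$-adic case of Lemma~\ref{lm:stable}, applied on $Z_a$, gives $1\leq\exp(C_0m\log^2B)\,p^{-t}$, a contradiction.
\end{proof}

\subsection{From interpolation to observability}

\begin{pr}\label{pr:obs}
There is $C_2=C_2(n)$ with the following property. Let $\Sigma\subset\Z^n$, let $0<r_1,\dots,r_n\leq\pi$, and let $m,N$ be positive integers. Put
\[
E=\prod_j(-r_j,r_j),\qquad Q=\prod_j\Big[-\frac{3N}{r_j},\frac{3N}{r_j}\Big],\qquad B=2+\max_j\frac{3N}{r_j}.
\]
Assume that $\rho((\Sigma-\zeta)\cap Q)\leq m$ for all $\zeta\in\Sigma$, and that $N\geq C_2\,m\log^2B$. Then every $u\in L^2(\T^n)$ with spectrum in $\Sigma$ satisfies
\[
\|u\|_{L^2(\T^n)}\leq e^N\|u\|_{L^2(E)}.
\]
\end{pr}

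\begin{proof}
Write $u=\sum c_\xi e^{i\xi\cdot y}$. Taking $C_2$ large, we have $N\geq4m+4$. For $|\alpha|\leq2m$, put
\[
\kappa_\alpha(\xi)=\xi^\alpha\prod_{j=1}^n\Big(\frac{\sin(r_j\xi_j/N)}{r_j\xi_j/N}\Big)^N,\qquad\psi_\alpha(y)=\sum_{\xi\in\Z^n}\kappa_\alpha(\xi)e^{-i\xi\cdot y}.
\]
With $s=r_j|\xi_j|/N$, the factor of $|\kappa_\alpha|$ that depends on $\xi_j$ is at most $B^{\alpha_j}\min(1,s^{-N/2-2})$. Consequently
\begin{equation}\label{eq:kappa}
\sum_{\xi}|\kappa_\alpha(\xi)|\leq CB^{2m+n},\qquad\sum_{\xi\notin Q}|\kappa_\alpha(\xi)|\leq CB^{2m+n}3^{-N/2}.
\end{equation}
Up to a constant factor, $\psi_0$ is the $N$-fold convolution of the uniform probability measure on $N^{-1}E$, and $\psi_\alpha$ is a derivative of $\psi_0$. So $\psi_\alpha$ vanishes outside $\overline E$. The Fourier coefficient of $\psi_\alpha u$ at $\zeta$ is $b_{\alpha,\zeta}=\sum_\xi c_{\zeta+\xi}\kappa_\alpha(\xi)$.

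Fix $\zeta\in\Sigma$. We apply Lemma~\ref{lm:stable} on $(\Sigma-\zeta)\cap Q$ to the function $\xi\mapsto c_{\zeta+\xi}\kappa_0(\xi)$. Since $\kappa_0(0)=1$, we obtain
\[
|c_\zeta|\leq\exp(C_0m\log^2B)\sum_{|\alpha|\leq2m}\Big(|b_{\alpha,\zeta}|+\sum_{\xi\notin Q}|\kappa_\alpha(\xi)|\,|c_{\zeta+\xi}|\Big).
\]
Now take the $\ell^2$ norm in $\zeta$. Parseval's identity, Young's inequality and \eqref{eq:kappa} give
\[
\|u\|_{L^2(\T^n)}\leq\exp(Cm\log^2B)\big(\|u\|_{L^2(E)}+3^{-N/2}\|u\|_{L^2(\T^n)}\big),
\]
with $C=C(n)$. If $C_2\geq4C$, the exponential is at most $e^{N/4}$, and the last term can be absorbed.
\end{proof}

\section{Interpolation at integer points}

This section is devoted to Theorem~\ref{thm:interp}. We write $\Ent$ for the Shannon entropy. All random variables take finitely many values.

\subsection{The cell decomposition}\label{sec:cells}

Let $F\subset\Z^n$ be finite and nonempty, and fix thresholds $0<\theta_0\leq\dots\leq\theta_{n-1}\leq1$. We assign each point of $F$ to a variety containing it, as follows. For $k=0,1,\dots,n-1$ in this order, repeat the following operation as long as it is possible: select a variety $V$ of dimension $k$ that contains at least $\theta_k(\deg V)\#F$ unassigned points of $F$, and assign all these points to $V$. At the end, assign the remaining points to $\C^n$. The points assigned to $V$ form the \emph{cell} of $V$. For $k<n$, the following two properties hold.
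\begin{enumerate}[label=(P\arabic*)]
\item The selected varieties of dimension $k$ have total degree at most $1/\theta_k$.
\item If $W$ is an algebraic set of dimension at most $k$ and total degree $\ell$, then at most $\theta_k\ell\,\#F$ points of $F\cap W$ are assigned to varieties of dimension larger than $k$.
\end{enumerate}
Property (P1) holds because the cells are disjoint. For (P2), a component $W'$ of $W$ of dimension $k'\leq k$ contains fewer than $\theta_{k'}(\deg W')\#F$ unassigned points at the end of stage $k'$.

\subsection{Residues modulo a random prime}

Fix $\eta\in(0,1)$, put $P=B^\eta$, and let $\mathcal P$ be the set of primes in $[P,2P]$. We denote by $o(1)$ any quantity that tends to $0$ as $B\to\infty$, at a rate depending only on $n$ and $\eta$. The next lemma is an entropy form of an argument from \cite{Wal12,Wal14}.

\begin{lm}\label{lm:sieve}
Let $1\leq k\leq n$, and let $X$ be a random point of $[B]^k$. Assume that $\Prob(g(X)=0)\leq1/P$ for every nonzero polynomial $g$ of degree at most $P$. If $p$ is uniform in $\mathcal P$ and independent of $X$, then
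\[
\Ent(X\bmod p\mid p)\geq(k-o(1))\log P .
\]
\end{lm}

\begin{proof}
Let $t=\lfloor P/\log^2B\rfloor$ and $N=\lfloor t^k/(2\,k!)\rfloor$. Let $X^{(1)},\dots,X^{(N)}$ be copies of $X$, independent of each other and of $(X,p)$. The number of monomials of degree at most $t$ lies between $2N$ and $(t+1)^k$. By Siegel's lemma, there is a nonzero integer polynomial $g$ of degree at most $t$, depending only on the $X^{(l)}$, which vanishes at these points and has coefficients of size at most $(t+1)^kB^t$. For large $B$, we get $|g(X)|\leq B^{3t}$.

If $X\equiv X^{(l)}\pmod p$ for some $l$, then $p$ divides $g(X)$. When $g(X)\neq0$, this holds for at most $3t\log B/\log P$ primes of $\mathcal P$. Since $\#\mathcal P\geq cP/\log P$, we obtain
\[
\Prob\big(X\equiv X^{(l)}\bmod p\ \text{ for some }l\big)\leq\frac1P+\frac{Ct\log B}{P}=o(1).
\]
Let $w=w(X,p)$ be the mass that the law of $X$ gives to the class $X+p\Z^k$. The left side equals $\mathbb E[1-(1-w)^N]$, which is at least $\frac12\Prob(w\geq1/N)$. Hence
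\[
\Ent(X\bmod p\mid p)=\mathbb E\log(1/w)\geq(1-o(1))\log N=(k-o(1))\log P.\qedhere
\]
\end{proof}

\subsection{Separating points by congruences}

\begin{pr}\label{pr:sep}
For all $n\geq1$ and $\eps>0$ there are $D,I,B_0$ with the following property. Let $B\geq B_0$, and let $Z\subset[B]^n$ be nonempty. There are primes $p_1,\dots,p_i$, not necessarily distinct, with $i\leq I$ and
\[
p_1\cdots p_i\leq B^\eps\mu_D(Z),
\]
such that at least half of the points $z\in Z$ satisfy
\begin{equation}\label{eq:small}
\#\{z'\in Z:\ z'\equiv z\bmod p_j\ \text{ for all }j\leq i\}\leq B^\eps .
\end{equation}
\end{pr}

\begin{proof}
Let $s$ be a large integer, to be chosen in terms of $n$ and $\eps$. Put $\eta=s^{-3}$, $P=B^\eta$ and $I=4s^3$. Let $D$ be given by Lemma~\ref{lm:cover} with $\gamma=\eta$, and write $\mu=\mu_D(Z)$. In this proof, $C$ depends only on $n$, and $B$ is large in terms of $n$ and $s$. A variety $V$ contains at most $(\deg V)(2B+1)^{\dim V}$ points of $[B]^n$, so $1\leq\mu\leq B^2$.

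\medskip

\emph{Step 1: The random varieties.} For $0\leq i\leq I$ and $0\leq k\leq n$, set
\[
\theta_k^{(i)}=P^{-3^{n-k}(1+i/I)}.
\]
These numbers lie in $[P^{-2\cdot3^n},P^{-1}]$ and satisfy
\begin{equation}\label{eq:theta}
\theta^{(i)}_{k-1}=\big(\theta^{(i)}_k\big)^3,\qquad\theta_k^{(i)}\leq P^{-1/I}\theta_k^{(i-1)}.
\end{equation}
For each nonempty $F\subset Z$ and each $i$, fix one outcome of the construction of Section~\ref{sec:cells} with the thresholds $\theta_k^{(i)}$. We call it the decomposition of $F$ at level $i$. By (P1), it has at most $P^C$ cells, and its varieties have degree at most $P^C$.

Let $X$ be uniform in $Z$ and let $p_1,\dots,p_I$ be uniform in $\mathcal P$, all independent. Put $X_j=X\bmod p_j$. For $A\subset\{1,\dots,I\}$, write $p_A=(p_j)_{j\in A}$, $X_A=(X_j)_{j\in A}$, and
\[
F_A=\{z\in Z:\ z\equiv X\bmod p_j\ \text{ for all }j\in A\}.
\]
Conditionally on $(p_A,X_A)$, the point $X$ is uniform in $F_A$. Let $Y_A$ be the variety to which $X$ is assigned in the decomposition of $F_A$ at level $\#A$.

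From now on, $\#A=i\geq1$, $j\in A$ and $A'=A\setminus\{j\}$. By symmetry, the numbers
\[
k_i=\mathbb E\dim Y_A,\qquad\delta_i=\Prob(Y_A\neq Y_{A'})
\]
depend only on $i$. We also put $k_0=\mathbb E\dim Y_\emptyset$.

\medskip

\emph{Step 2: The variety changes only when its dimension drops.} We claim that
\begin{equation}\label{eq:stab}
\delta_i\leq k_{i-1}-k_i+o(1).
\end{equation}
Condition on $(p_A,X_A)$. This fixes $F_A$, $F_{A'}$ and their decompositions.

Suppose first that $\dim Y_{A'}=k<\dim Y_A$. Then $X$ lies in the union of the $k$-dimensional varieties selected for $F_{A'}$, whose total degree is at most $1/\theta_k^{(i-1)}$. By (P2) for $F_A$, this event has probability at most $\theta_k^{(i)}/\theta_k^{(i-1)}\leq P^{-1/I}$.

Suppose next that $Y_A\neq Y_{A'}$ and that both have dimension $k$. Then $1\leq k<n$, and $X$ lies in $V\cap V'$ for two distinct $k$-dimensional varieties, selected for $F_A$ and $F_{A'}$ respectively. The union of all these intersections has dimension at most $k-1$. By (P1) and B\'ezout's inequality, its total degree is at most $(\theta_k^{(i)})^{-2}$. By (P2) and \eqref{eq:theta}, this event has probability at most $\theta_k^{(i)}\leq1/P$.

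Thus, outside an event of probability $o(1)$, either $Y_A=Y_{A'}$ or $\dim Y_A\leq\dim Y_{A'}-1$. This proves \eqref{eq:stab}.

\medskip

\emph{Step 3: The information carried by one residue.} We claim that
\begin{equation}\label{eq:gain}
\Ent(X_j\mid p_A,X_{A'},Y_{A'})\geq(k_{i-1}-o(1))\log P .
\end{equation}
Condition on $(p_{A'},X_{A'})$ and on $Y_{A'}=V$. Then $X$ is uniform in the cell $\mathcal C$ of $V$, and $p_j$ is still uniform and independent of $X$. Suppose that $k=\dim V\geq1$, and write $\theta_k=\theta_k^{(i-1)}$. We may assume that
\[
\#\mathcal C\geq\theta_k(\deg V)\,\#F_{A'}.
\]
Indeed, this holds by construction for $k<n$, and for $k=n$ it fails only on an event of probability at most $\theta_n\leq1/P$.

Choose $k$ coordinates that are algebraically independent on $V$. Let $g$ be a nonzero polynomial of degree at most $P$ in these coordinates. The set $V\cap\{g=0\}$ has dimension at most $k-1$ and total degree at most $P\deg V$. By (P2), the number of points of $\mathcal C$ in this set is at most
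\[
\theta_{k-1}P(\deg V)\,\#F_{A'}\leq\theta_k^2P\,\#\mathcal C\leq\#\mathcal C/P .
\]
So Lemma~\ref{lm:sieve} applies to these $k$ coordinates of $X$, and the conditional entropy of $X_j$ given $p_j$ is at least $(k-o(1))\log P$. Averaging gives \eqref{eq:gain}.

We now replace $Y_{A'}$ by $Y_A$. Given $(p_A,X_{A'})$, there are at most $(2P)^n$ possibilities for $F_A$, hence at most $P^C$ for $Y_A$. Fano's inequality gives
\[
\Ent(Y_A\mid p_A,X_{A'},Y_{A'})\leq\log2+C\delta_i\log P .
\]
Therefore
\begin{align}
\Ent(X_j\mid p_A,X_{A'},Y_A)&\geq\Ent(X_j\mid p_A,X_{A'},Y_{A'})-\Ent(Y_A\mid p_A,X_{A'},Y_{A'})\notag\\
&\geq(k_{i-1}-C\delta_i-o(1))\log P .\label{eq:gain2}
\end{align}

\emph{Step 4: Two estimates for $\Ent(X\mid Y_A)$.} The variable $X_A$ is a function of $(X,p_A)$, and conditioning reduces entropy. The chain rule and \eqref{eq:gain2} thus give
\begin{equation}\label{eq:lower}
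\begin{aligned}
\Ent(X\mid Y_A)\geq\Ent(X_A\mid p_A,Y_A)&\geq\sum_{j\in A}\Ent(X_j\mid p_A,X_{A\setminus\{j\}},Y_A)\\
&\geq i\,(k_{i-1}-C\delta_i-o(1))\log P .
\end{aligned}
\end{equation}
On the other hand, $X\in Z\cap Y_A$ and $\deg Y_A\leq P^C$. By Lemma~\ref{lm:cover} and the definition of $\mu$, we have $\#(Z\cap Y_A)\leq P^C\mu^{\dim Y_A}$. With $i_0=\lceil\log\mu/\log P\rceil\leq2s^3$, it follows that
\begin{equation}\label{eq:upper}
\Ent(X\mid Y_A)\leq(i_0k_i+C)\log P .
\end{equation}

\emph{Step 5: Choice of $i$.} Sum \eqref{eq:stab} over $i_0+s^2<i\leq i_0+2s^2$. All these indices are at most $I$. Since $0\leq k_i\leq n$, one of them satisfies $\delta_i\leq n/s^2+o(1)$. Also $k_{i-1}\geq k_i-o(1)$, by \eqref{eq:stab}. For this $i$, the inequalities \eqref{eq:lower} and \eqref{eq:upper} give
\[
s^2k_i\leq(i-i_0)k_i\leq C+CI\delta_i+o(1)\leq Cs+o(1).
\]
So $k_i\leq1/2$ when $s$ and then $B$ are large.

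Take $A=\{1,\dots,i\}$. With probability at least $1/2$, the variety $Y_A$ is a point. A point can be selected only if $1\geq\theta_0^{(i)}\#F_A$, and in that case $\#F_A\leq P^{2\cdot3^n}$. By averaging, we can fix $p_1,\dots,p_i$ so that this bound holds for at least half of the values of $X$. Finally,
\[
p_1\cdots p_i\leq2^IP^{i_0+2s^2}\leq2^IB^{3/s}\mu .
\]
The proposition follows if $s$ is large in terms of $n$ and $\eps$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:interp}}

We may assume that $Z$ is nonempty and, since $\rho(Z)\leq\#Z$, that $B\geq B_0$. Let $Z'$ be the set of points that satisfy \eqref{eq:small}. Each class of $Z'$ modulo $p_1,\dots,p_i$ has $\rho^+\leq B^\eps$. Applying Lemma~\ref{lm:classes} with each of these primes in turn, we obtain
\[
\rho(Z')\leq(C_1\log^2B)^i\,p_1\cdots p_i\,B^\eps\leq CB^{3\eps}\mu_D(Z).
\]
Now repeat the argument with $Z\setminus Z'$, which has at most $\#Z/2$ points and satisfies $\mu_D(Z\setminus Z')\leq\mu_D(Z)$. In this way $Z$ is split into $O(\log B)$ sets, all obeying the same bound. Lemma~\ref{lm:union} gives $\rho(Z)\leq CB^{4\eps}\mu_D(Z)$, and $\eps$ is arbitrary.\qed

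\begin{proof}[Proof of Corollary~\ref{cor:turan}]
Apply Proposition~\ref{pr:obs} with $\Sigma=Z$, $r_j=r/\sqrt n$, $m=\rho^+(Z)$ and $N=\lceil Am\log^2(B/r)\rceil$. Since $m\leq(2B+1)^n$, its hypothesis holds when $A=A(n)$ is large. Theorem~\ref{thm:interp} then gives the required bound on $N$.
\end{proof}

\section{Quantitative observability and vanishing of eigenfunctions}

\subsection{Integer points on spheres}

By a sphere of dimension $\sigma$ we mean a Euclidean sphere, of any centre and any positive radius, in an affine subspace of $\R^d$ of dimension $\sigma+1$. Put $\beta(1)=1/4$ and $\beta(k)=k-1$ for $k\geq2$.

\begin{lm}\label{lm:sphere}
Let $\Sph\subset\R^d$ be a sphere of dimension $\sigma\geq1$, let $R\geq2$, and put $Z=\Sph\cap[R]^d$. Let $V\subset\C^d$ be a variety of dimension $k\geq1$ and degree at most $D$. Then, with $C=C(d,D,\eps)$,
\begin{equation}\label{eq:sphere1}
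\#Z\leq CR^{\sigma-1+\eps},\qquad\#(Z\cap V)\leq CR^{\beta(k)+\eps},\qquad\#(Z\cap V)\leq CR^{k(1-1/\sigma)+\eps}.
\end{equation}
Consequently, with $C=C(d,\eps)$,
\begin{equation}\label{eq:sphere2}
\rho(Z)\leq CR^{1-1/\sigma+\eps}.
\end{equation}
\end{lm}

\begin{proof}
The affine span of $\Sph$ is parametrized by $\sigma+1$ of the coordinates. Fixing $\sigma-1$ of these leaves a circle or at most one point. So the first bound follows from Lemma~\ref{lm:circle}.

We prove the second bound by induction on $k$, for all $D$. The sphere lies in a quadric $\mathcal Q=\{x\in\C^d:\sum_j(x_j-a_j)^2=b\}$ with $a,b$ real. We may assume that $V\subset\mathcal Q$ and that $V$ is defined over $\Q$. Otherwise $Z\cap V$ lies on boundedly many varieties of smaller dimension and bounded degree.

The degree of $V$ is then even. Indeed, a general real affine subspace of dimension $d-k$ meets $V$ in exactly $\deg V$ complex points. We can choose it disjoint from the compact set $\mathcal Q\cap\R^d$, and then these points come in conjugate pairs.

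If $\deg V=2$, then $V$ spans a rational affine subspace of dimension $k+1$. So $Z\cap V$ lies on a sphere of dimension $k$ or has at most one point, and the first bound applies. If $\deg V\geq4$, we use (D1) for $k=1$ and (D2) for $k\geq2$. The latter applies because $\mathcal Q$ contains no line with a real direction vector.

The third bound follows from the first one when $k\geq\sigma$, and from the second one when $k<\sigma$. It gives $\mu_D(Z)\leq CR^{1-1/\sigma+\eps}$, and Theorem~\ref{thm:interp} yields \eqref{eq:sphere2}.
\end{proof}

\subsection{Integer points on the paraboloid}

\begin{lm}\label{lm:parab}
Let $L,H\geq2$, $M=L^{d-2}H$ and $\xi\in\Z^d$. The set
\[
S=\big\{(x,\tau)\in\Z^d\times\Z:\ \tau=|x|^2+2\xi\cdot x,\ \ \max_j|x_j|\leq LM,\ \ |\tau|\leq HM\big\}
\]
satisfies $\rho(S)\leq C(LH)^\eps M$, with $C=C(d,\eps)$.
\end{lm}

\begin{proof}
Put $R=LM$ and $W=HM$. Both are at most $(LH)^d$. The notation $\lesssim$ hides a factor $C(d,D,\eps)(LH)^\eps$. By Theorem~\ref{thm:interp}, it suffices to prove that
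\[
\#(S\cap V)\lesssim M^k
\]
for every variety $V\subset\C^{d+1}$ of dimension $k$ and degree at most $D$. We use induction on $k$, the case $k=0$ being trivial. As in the previous proof, we may assume that $V$ is defined over $\Q$ and contained in the complex paraboloid. In particular $k\leq d$. Note that each slice of $S$ with $\tau$ fixed lies on a sphere of dimension $d-1$, or has at most one point.

If $\tau$ is constant on $V$, then \eqref{eq:sphere1} gives $\#(S\cap V)\lesssim R^{k(d-2)/(d-1)}$. This is enough, since $R^{d-2}\leq M^{d-1}$.

Assume now that $\tau$ is not constant on $V$. The slices of $V$ have dimension at most $k-1$ and total degree at most $D$, so \eqref{eq:sphere1} gives
\begin{equation}\label{eq:slice}
\#(S\cap V)\lesssim WR^{\beta(k-1)}\qquad\text{for }k\geq2.
\end{equation}
For $k\geq3$, the right side is $HL^{k-2}M^{k-1}\leq M^k$. It remains to treat $k=1,2$. Let $V'$ be the projection of $V$ to the variables $x$. It is a variety of dimension $k$ and degree at most $D$, defined over $\Q$.

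\medskip

\emph{Case 1: $V'$ is an affine subspace.} If $k=2$, each slice lies on a circle, and we get $\#(S\cap V)\lesssim W\leq M^2$. If $k=1$, parametrize the integer points of $V'$ by an integer. Then $\tau$ is a quadratic polynomial in this integer with leading coefficient at least $1$. Hence $\#(S\cap V)\lesssim W^{1/2}\leq M$.

\emph{Case 2: $\deg V'\geq2$ and $d\geq3$.} Here $M\geq LH$, and (D1) gives $\#(S\cap V)\lesssim R^{k-1/2}$. If $k=1$, we have $R^{1/2}\leq M$. If $k=2$ and $H\geq L^2$, we have $L^3\leq M$, so $R^{3/2}\leq M^2$. If $k=2$ and $H\leq L^2$, we use \eqref{eq:slice} instead. As $H^4L\leq M^3$, we find $WR^{1/4}=(H^4L)^{1/4}M^{5/4}\leq M^2$.

\emph{Case 3: $\deg V'\geq2$ and $d=2$.} Then $k=1$ and $W=M^2$. For $j=1,2$, let $f_j(x_j,\tau)$ be an absolutely irreducible integer polynomial vanishing on $V$. If $\deg_{x_j}f_j=1$ for both $j$, then $x_1$ and $x_2$ are real rational functions of $\tau$ on $V$. They satisfy $|x+\xi|^2=\tau+|\xi|^2$ for all but finitely many real $\tau$, which is absurd as $\tau\to-\infty$. So (D3) applies to one of the $f_j$. Each pair $(x_j,\tau)$ comes from at most two points of $S$, and we obtain $\#(S\cap V)\lesssim W^{1/2}=M$.
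\end{proof}

\subsection{Proof of Theorem~\ref{thm:obs}}

The solution $u=\sum c_\xi e^{i(\xi\cdot x+|\xi|^2t)}$ of \eqref{eq:schro} is a function on $\T^{d+1}$ with spectrum in $\Sigma=\{(\xi,|\xi|^2):\xi\in\Z^d\}$. Write $\omega=\ball(x_0,r)$. We take $r_0<1$.

\medskip

\emph{Step 1: The upper bound.} The set $\omega\times(0,T)$ contains a translate of the box $E$ with $r_1=\dots=r_d=r/\sqrt d$ and $r_{d+1}=T/2$. Let $0<\eps<1$, let $A$ be a large constant, and put
\[
\Lambda=A(rT)^{-\eps},\qquad L=\frac\Lambda r,\qquad H=\frac\Lambda T,\qquad M=L^{d-2}H,\qquad N=\Big\lfloor\frac{\Lambda M}{6d}\Big\rfloor .
\]
Since $\Lambda\geq A/(2\pi)$, we have $L,H\geq2$. Moreover $LH=\Lambda^2/(rT)\leq\Lambda^{2+1/\eps}$.

With the notation of Proposition~\ref{pr:obs}, the box $Q$ is contained in $[-LM,LM]^d\times[-HM,HM]$, and $\log B\leq C\log\Lambda$. For $\zeta=(\xi,|\xi|^2)$, the set $(\Sigma-\zeta)\cap Q$ is contained in the set $S$ of Lemma~\ref{lm:parab}. Applying that lemma with the exponent $(4+2/\eps)^{-1}$, we can take $m\leq C\Lambda^{1/2}M$. Here $C$ depends only on $d$ and $\eps$. Hence $C_2m\log^2B\leq N$ when $A=A(d,\eps)$ is large, and Proposition~\ref{pr:obs} gives
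\[
2\pi\|u_0\|^2_{L^2(\T^d)}\leq e^{2N}\int_0^T\|u(t)\|_{L^2(\omega)}^2\,dt,\qquad N\leq\Lambda^d\,\frac{r^{2-d}}T .
\]
This is the upper bound in \eqref{eq:main}, with $d\eps$ in place of $\eps$.

\medskip

\emph{Step 2: The lower bound.} We adapt the dimension count of \cite{Tau17,GMZ24}. Take $x_0=0$. We choose three constants depending only on $d$, in this order: $c_0$ small, $M_0$ large, and $r_0$ small. Put $M=\lfloor c_0r^{2-d}/T\rfloor$.

If $M<M_0$, constant solutions give $\Cobs(T,\omega)\geq(2\pi)^d/(T|\omega|)\geq e^{M_0}$, which is enough. So assume that $M\geq M_0$, and put $R=M/(20r)$ and $W=M/(20T)$. As $r\leq r_0$, we have $R\geq1$ and $W\leq R^2$. By the pigeonhole principle, there is $\tau_0$ such that the number of $\xi\in\Z^d$ with $|\xi|\leq R$ and $\tau_0\leq|\xi|^2\leq\tau_0+W$ is at least
\[
c'R^{d-2}W\geq c''M^d/c_0>2(M+1)^d .
\]
Let $F$ consist of $2(M+1)^d+1$ of these points.

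Put $\tau=|\xi|^2-\tau_0$. By eliminating $\xi_1^2$, every polynomial of degree at most $M$ in $(\xi,\tau)$ becomes a combination of monomials $\xi^\alpha\tau^l$ with $\alpha_1\leq1$ and $|\alpha|+l\leq M$. There are at most $2(M+1)^d$ such monomials. Hence there is a nonzero $c:F\to\C$ that annihilates all these polynomials.

For the corresponding solution, $|u(t,x)|=|\sum_Fc_\xi e^{i(\xi\cdot x+\tau t)}|$. On $\omega\times(0,T)$ the phases have absolute value at most $Rr+WT=M/10$. Taylor's formula gives
\[
|u(t,x)|\leq\frac{(M/10)^{M+1}}{(M+1)!}\sum_F|c_\xi|\leq CM^{d/2}e^{-M}\|u_0\|_{L^2(\T^d)}\qquad\text{on }\omega\times(0,T).
\]
For $M_0$ large, we conclude that $\Cobs(T,\omega)\geq e^M\geq\exp(c_0r^{2-d}/(2T))$.\qed

\subsection{Proof of Theorem~\ref{thm:eig}}

Let $\Sigma=\{\xi\in\Z^d:|\xi|=\lambda\}$. We may assume that $\eps\leq1$.

\medskip

\emph{Proof of (i).} The order of vanishing is at most $\rho(\Sigma)$. So the first bound is \eqref{eq:sphere2} with $\sigma=d-1$.

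The second bound is trivial for $d=2$, since $\rho(\Sigma)\leq\#\Sigma$. For $d\geq3$, it follows from the first one as soon as $\mathcal N_d(\lambda)\geq c_\eps\lambda^{d-2-\eps}$ for every $\eps>0$. This classical estimate \cite{Gro85} holds for $d\geq5$. It also holds for $d=4$ if $8\nmid\lambda^2$, and for $d=3$ if $4\nmid\lambda^2$ and $\Sigma\neq\emptyset$ (with Siegel's ineffective constant). In the remaining cases, all points of $\Sigma$ have even coordinates. We then divide $\Sigma$ by $2$ as often as needed, which changes neither $\rho(\Sigma)$ nor $\#\Sigma$.

\medskip

\emph{Proof of (ii) and (iii).} Let $\sigma=d-1$ for (ii), and $\sigma=d-2$ for (iii). We apply Proposition~\ref{pr:obs} with $n=d$, $r_j=r/\sqrt d$ and $N=\lceil Ar^{1-\sigma-\eps}\rceil$, where $A$ is a large constant. Then $Q=[-R,R]^d$ with $R=3\sqrt d\,N/r$.

We first check that each set $(\Sigma-\zeta)\cap Q$, $\zeta\in\Sigma$, lies on a sphere of dimension $\sigma$. This is clear for (ii). For (iii) we use Jarn\'ik's argument \cite{Jar26}. Every $x\in(\Sigma-\zeta)\cap Q$ has component $-|x|^2/(2\lambda)$ in the direction of $\zeta$. So the determinant of any $d$ such vectors is an integer of size $O(R^{d+1}/\lambda)$. As $R^{d+1}\leq C'r^{-d^2}$ with $C'=C'(d,A)$, this determinant vanishes when $\lambda\geq Cr^{-d^2}$ and $C$ is large. The set then lies in a hyperplane, hence on a sphere of dimension $d-2$.

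By \eqref{eq:sphere2}, for any $\gamma>0$ we can choose $m$ with
\[
C_2\,m\log^2(R+2)\leq C_\gamma(N/r)^{1-1/\sigma+\gamma}.
\]
Take $\gamma$ so small that $(\sigma-1+\eps)(1/\sigma-\gamma)\geq1-1/\sigma+\gamma$. The right side above is then at most $N$ if $A$ is large. Proposition~\ref{pr:obs} gives $\|u\|_{L^2(\T^d)}\leq e^N\|u\|_{L^2(\ball(x_0,r))}$, which is the required estimate in both cases.

Finally, let $\nu$ be the weak limit of $|u_j|^2dx$. Then
\[
\nu(\ball(x_0,r))\geq\limsup_{j\to\infty}\|u_j\|^2_{L^2(\ball(x_0,r/2))},
\]
and the estimate just proved applies to $u_j$ for all large $j$.\qed

\begin{thebibliography}{CCDN20}

\bibitem[AM14]{AM14} N.~Anantharaman and F.~Maci\`a. Semiclassical measures for the Schr\"odinger equation on the torus. \emph{J. Eur. Math. Soc.}, 16:1253--1288, 2014.

\bibitem[BBZ13]{BBZ13} J.~Bourgain, N.~Burq, and M.~Zworski. Control for Schr\"odinger operators on 2-tori: rough potentials. \emph{J. Eur. Math. Soc.}, 15:1597--1628, 2013.

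\bibitem[BCN24]{BCN24} G.~Binyamini, R.~Cluckers, and D.~Novikov. Bounds for rational points on algebraic curves, optimal in the degree, and dimension growth. \emph{Int. Math. Res. Not. IMRN}, 2024.

\bibitem[Bou14]{Bou14} J.~Bourgain. On the control problem for Schr\"odinger operators on tori. In \emph{Geometric aspects of functional analysis}, Lecture Notes in Math. 2116, pages 97--105. Springer, 2014.

\bibitem[BP89]{BP89} E.~Bombieri and J.~Pila. The number of integral points on arcs and ovals. \emph{Duke Math. J.}, 59:337--357, 1989.

\bibitem[BR11]{BR11} J.~Bourgain and Z.~Rudnick. On the geometry of the nodal lines of eigenfunctions of the two-dimensional torus. \emph{Ann. Henri Poincar\'e}, 12:1027--1053, 2011.

\bibitem[BZ25]{BZ25} N.~Burq and H.~Zhu. Observability of Schr\"odinger propagators on tori in rough settings. arXiv:2509.23965, 2025.

\bibitem[CCDN20]{CCDN20} W.~Castryck, R.~Cluckers, P.~Dittmann, and K.~H. Nguyen. The dimension growth conjecture, polynomial in the degree and without logarithmic factors. \emph{Algebra Number Theory}, 14:2261--2294, 2020. arXiv:1904.13109.

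\bibitem[Cha89]{Cha89} M.~Chardin. Une majoration de la fonction de Hilbert et ses cons\'equences pour l'interpolation alg\'ebrique. \emph{Bull. Soc. Math. France}, 117:305--318, 1989.

\bibitem[Con76]{Con76} B.~Connes. Sur les coefficients des s\'eries trigonom\'etriques convergentes sph\'eriquement. \emph{C. R. Acad. Sci. Paris S\'er. A}, 283:159--161, 1976.

\bibitem[Cor07]{Cor07} J.-M. Coron. \emph{Control and nonlinearity}. American Mathematical Society, 2007.

\bibitem[DF88]{DF88} H.~Donnelly and C.~Fefferman. Nodal sets of eigenfunctions on Riemannian manifolds. \emph{Invent. Math.}, 93:161--183, 1988.

\bibitem[EGH96]{EGH96} D.~Eisenbud, M.~Green, and J.~Harris. Cayley--Bacharach theorems and conjectures. \emph{Bull. Amer. Math. Soc.}, 33:295--324, 1996.

\bibitem[FM06]{FM06} N.~Fontes-Merz. A multidimensional version of Tur\'an's lemma. \emph{J. Approx. Theory}, 140:27--30, 2006.

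\bibitem[GMZ24]{GMZ24} P.~Germain, I.~Moyano, and H.~Zhu. On the vanishing of eigenfunctions of the Laplacian on tori. arXiv:2406.19925, 2024.

\bibitem[Gro85]{Gro85} E.~Grosswald. \emph{Representations of integers as sums of squares}. Springer, 1985.

\bibitem[HB02]{HB02} D.~R. Heath-Brown. The density of rational points on curves and surfaces. \emph{Ann. of Math.}, 155:553--595, 2002.

\bibitem[Hez18]{Hez18} H.~Hezari. Applications of small-scale quantum ergodicity in nodal sets. \emph{Anal. PDE}, 11:855--871, 2018.

\bibitem[Jaf90]{Jaf90} S.~Jaffard. Contr\^ole interne exact des vibrations d'une plaque rectangulaire. \emph{Portugal. Math.}, 47:423--429, 1990.

\bibitem[Jar26]{Jar26} V.~Jarn\'ik. \"Uber die Gitterpunkte auf konvexen Kurven. \emph{Math. Z.}, 24:500--518, 1926.

\bibitem[Kah62]{Kah62} J.-P. Kahane. Pseudo-p\'eriodicit\'e et s\'eries de Fourier lacunaires. \emph{Ann. Sci. \'Ecole Norm. Sup.}, 79:93--150, 1962.

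\bibitem[Kom92]{Kom92} V.~Komornik. On the exact internal controllability of a Petrowsky system. \emph{J. Math. Pures Appl.}, 71:331--342, 1992.

\bibitem[LBY26]{LBY26} K.~Le Balc'h and J.~Yu. Quantitative observability of the Schr\"odinger equation in the torus from open sets. arXiv:2605.02480, 2026.

\bibitem[LR17]{LR17} S.~Lester and Z.~Rudnick. Small scale equidistribution of eigenfunctions on the torus. \emph{Comm. Math. Phys.}, 350:279--300, 2017.

\bibitem[Mil04]{Mil04} L.~Miller. How violent are fast controls for Schr\"odinger and plate vibrations? \emph{Arch. Ration. Mech. Anal.}, 172:429--456, 2004.

\bibitem[Naz93]{Naz93} F.~L. Nazarov. Local estimates for exponential polynomials and their applications to inequalities of the uncertainty principle type. \emph{Algebra i Analiz}, 5(4):3--66, 1993.

\bibitem[Pil95]{Pil95} J.~Pila. Density of integral and rational points on varieties. \emph{Ast\'erisque}, 228:183--187, 1995.

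\bibitem[Tao16]{TTao16} T.~Tao. The logarithmically averaged Chowla and Elliott conjectures for two-point correlations. \emph{Forum Math. Pi}, 4:e8, 2016.

\bibitem[Tao21]{Tao21} Z.~Tao. Exact control for the Schr\"odinger equation on the torus from small balls. \emph{Pure Appl. Anal.}, 3:387--401, 2021.

\bibitem[T\"au17]{Tau17} M.~T\"aufer. Laplace-eigenfunctions on the torus with high vanishing order. arXiv:1710.09328, 2017.

\bibitem[TT09]{TT09} G.~Tenenbaum and M.~Tucsnak. Fast and strongly localized observation for the Schr\"odinger equation. \emph{Trans. Amer. Math. Soc.}, 361:951--977, 2009.

\bibitem[Ver24]{Ver24} F.~Vermeulen. Dimension growth for affine varieties. \emph{Int. Math. Res. Not. IMRN}, 2024. arXiv:2311.05433.

\bibitem[Wal12]{Wal12} M.~N. Walsh. The inverse sieve problem in high dimensions. \emph{Duke Math. J.}, 161:2001--2022, 2012.

\bibitem[Wal14]{Wal14} M.~N. Walsh. The algebraicity of ill-distributed sets. \emph{Geom. Funct. Anal.}, 24:959--967, 2014.

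\end{thebibliography}

\end{document}
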